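\documentclass[USenglish,a4paper,numberwithinsect,cleveref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb,tabularx}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\problemdef}[3]{\begin{center}\fbox{\begin{minipage}{0.95\textwidth}
\textsc{#1}\\[4pt]
\begin{tabularx}{\textwidth}{@{}lX@{}}Input: & #2\\ Task: & #3\end{tabularx}
\end{minipage}}\end{center}}

\title{Coloring Matchoids: Asymptotically Tight Shannon and Gupta Bounds}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Coloring Matchoids}
\authorrunning{Claude}

\begin{document}
\maketitle

\begin{abstract}
In a matchoid, each vertex of a multigraph carries a matroid on its incident
edges, and a matching is an edge set that is independent at every vertex. We
ask how many matchings are needed to cover all edges if $\Delta$ independent
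sets suffice at each single vertex. For matroids of rank one, this is edge
coloring, and Shannon's theorem gives the tight bound $\lfloor3\Delta/2\rfloor$.

We prove that $3\Delta/2+\Oh(\sqrt\Delta)$ matchings suffice for arbitrary
matroids. The error term depends neither on the number of edges nor on the
ranks. We also extend Gupta's theorem on disjoint edge covers: if every matroid
has $k$ disjoint bases, then there are $3k/4-\Oh(\sqrt k)$ disjoint edge sets
that are spanning at every vertex. If the multigraph has odd girth at least $g$,
the two constants improve to $g/(g-1)$ and $g/(g+1)$. All these constants are
best possible. Both results follow from one rounding lemma, which selects many
matchings at once and spreads the unavoidable losses evenly over every matroid.
\end{abstract}

\section{Introduction}

Many scheduling tasks consist of jobs that each occupy two stations. If a
station can serve only one job at a time, then a schedule is an edge coloring of
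a multigraph. Shannon~\cite{Shannon49} proved that $\lfloor3\Delta/2\rfloor$
rounds suffice when no station has more than $\Delta$ jobs, and a triangle with
parallel edges shows that this is tight. Thus, coordinating the stations costs a
factor of at most $3/2$ over what the busiest station needs on its own. We ask
whether this remains true if a station can serve several jobs at once, provided
that they are independent in a matroid.

The resulting structure is a \emph{matchoid}, a common generalization of graph
matching and matroid intersection that was proposed by Edmonds and studied by
Jenkyns~\cite{Jenkyns74}. A matchoid $\cM=(M_v)_{v\in V}$ on a finite set $E$
consists of matroids $M_v$ on sets $E_v\subseteq E$ such that each element lies
in at most two of these sets. A set $I\subseteq E$ is a \emph{matching} if every
$I\cap E_v$ is independent in $M_v$. It is a \emph{cover} if every $I\cap E_v$
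is spanning in $M_v$.

\problemdef{Matchoid Coloring}{A matchoid $\cM$ on $E$ whose matroids are
loopless.}{Partition $E$ into as few matchings as possible.}

We write $\chi(\cM)$ for the optimum. A lower bound is the \emph{density}
\[
 \Delta(\cM)=\max_{v\in V}\ \max_{\varnothing\neq X\subseteq E_v}\frac{|X|}{r_v(X)},
\]
where $r_v$ is the rank function of $M_v$. By a theorem of
Edmonds~\cite{Edmonds65a}, each single $E_v$ can be partitioned into
$\lceil\Delta(\cM)\rceil$ independent sets. The \emph{graph} of $\cM$ is the
multigraph on $V$ with an edge $uv$ for every element of $E_u\cap E_v$, where
$u\neq v$. The \emph{odd girth} of $\cM$ is the length of a shortest odd cycle in
this graph, or infinity if there is none. It is always at least three.

The classical proofs of Shannon's theorem swap colors along alternating paths or
split the graph along an Euler tour. Neither tool carries over. For example, the
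graphic matroid of $K_4$ and the partition matroid given by the three perfect
matchings of $K_4$ form a bipartite matchoid of density two that needs three
colors. We show that such obstructions affect only lower-order terms.

\subsection{Our Contribution}

We determine the optimal leading constant for coloring matchoids and for packing
covers, for every odd girth. All constants hidden in $\Oh(\cdot)$ are absolute.

\subparagraph*{A Shannon Bound (\Cref{sec:coloring}).}
Our main result is the following.

\begin{theorem}\label{thm:coloring}
Let $g\geq3$ be odd. Every loopless matchoid $\cM$ of density $\Delta$ and odd
girth at least $g$ satisfies
\[
 \chi(\cM)\leq\frac{g}{g-1}\,\Delta+\Oh\bigl(\sqrt{g\Delta}\bigr).
\]
In particular, every loopless matchoid satisfies
$\chi(\cM)\leq\frac32\Delta+\Oh(\sqrt\Delta)$.
\end{theorem}

The matroids need not be representable or base orderable, and their sizes and
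ranks may be arbitrarily large compared with $\Delta$.

\subparagraph*{A Gupta Bound (\Cref{sec:covers}).}
The same method applies to the packing problem for covers.

\begin{theorem}\label{thm:covers}
Let $g\geq3$ be odd, and let $\cM$ be a matchoid of odd girth at least $g$ in
which every matroid has $k$ pairwise disjoint bases. Then $\cM$ has at least
\[
 \frac{g}{g+1}\,k-\Oh\bigl(\sqrt{gk}\bigr)
\]
pairwise disjoint covers. In particular, $\frac34k-\Oh(\sqrt k)$ disjoint covers
exist without any assumption on the odd girth.
\end{theorem}

\subparagraph*{Tightness (\Cref{sec:tightness}).}
Both leading constants are optimal for every odd $g$ (\Cref{prop:tight}). We do
not know whether the error terms are necessary. In particular, we do not prove
the exact bound $\lfloor3\Delta/2\rfloor$.

\subparagraph*{Organization.}
\Cref{sec:preliminaries} fixes notation, and \Cref{sec:overview} outlines the
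argument. \Cref{sec:monitors} develops a device for maintaining matroid
constraints during rounding. \Cref{sec:rounding} proves the rounding lemma, from
which \Cref{sec:bounds} derives both theorems.

\subsection{Related Work}

For multigraphs, Goldberg~\cite{Goldberg84} refined Shannon's bound in terms of
the odd girth, with the leading constant of \Cref{thm:coloring}.
Gupta~\cite{Gupta78} obtained $\lfloor(3k+1)/4\rfloor$ disjoint edge covers at
minimum degree $k$. Kahn~\cite{Kahn96} showed that the chromatic index is
asymptotic to its fractional relaxation. Alon and Kim~\cite{AlonKim97}
conjectured an asymptotic extension of Shannon's bound to hypergraphs, for which
Qiao, Lu, and Song~\cite{QLS26} recently gave a proof. In our terminology, all
these results concern matroids of rank one.

For general matroids, most work concerns intersections, that is, matroids on a
common ground set. Intersections of two matroids correspond to bipartite
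matchoids. Aharoni and Berger~\cite{AB06} proved the bound $2\lceil\Delta\rceil$
for them and conjectured $\lceil\Delta\rceil+1$. Berger and Guo~\cite{BG25}
bounded the chromatic number by the sum of the two individual ones. Arndt et
al.~\cite{AMPSZ26} gave approximation algorithms, and bounds for several
matroids appear in~\cite{ABGK25}; see also the recent
preprints~\cite{ABJKZ26,BCKS26}. Our subject is the non-bipartite case, where
odd cycles force a loss by a constant factor.

The fractional version of our problem is understood. Lee, Sviridenko, and
Vondr\'ak~\cite{LSV13} studied the integrality gap of the natural relaxation
when each element lies in at most $p$ matroids, and Cong and Zhao~\cite{CZ26}
proved the weighted bound $p-1+1/p$. For $p=2$, this gives a fractional coloring
of weight $3\Delta/2$. Sampling colors from a fractional coloring, however,
incurs a loss that grows with $|E|$.

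Our proofs build on three known ideas. Dropping a constraint once it contains few
fractional variables is due to Beck and Fiala~\cite{BF81}. Splitting a matroid
along a tight set during rounding is the iterative refinement of Linhares,
Olver, Swamy, and Zenklusen~\cite{LOSZ20}, which Arndt et al.~\cite{AMPSZ26}
applied to coloring. Breaking long alternating paths at evenly distributed
positions is used in the dependent rounding of Chekuri, Vondr\'ak, and
Zenklusen~\cite{CVZ11}. In our procedure, the position of each break is itself a
fractional variable that is rounded together with all others.

\section{Preliminaries}\label{sec:preliminaries}

\subparagraph*{Matroids.}
We follow the terminology of Oxley~\cite{Oxley11}. Let $N$ be a matroid with
ground set $B$ and rank function $r$. For $A\subseteq B$, we write $N|A$ for the
restriction to $A$. The contraction $N/A$ has ground set $B\setminus A$ and rank
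function $X\mapsto r(X\cup A)-r(A)$. The dual of $N$ has rank function
\begin{equation}\label{eq:dual}
 r^*(X)=|X|-r(B)+r(B\setminus X),
\end{equation}
and its independent sets are the complements of the spanning sets of $N$.
Restricting some matroids of a matchoid does not decrease its odd girth.

\subparagraph*{Sparse and Spanning Vectors.}
We write $\one_X$ for the indicator vector of $X$, and $y(X)=\sum_{e\in X}y_e$.
A nonnegative vector $y$ is
\begin{itemize}
\item \emph{$t$-sparse} for $N$ if $y(X)\leq t\,r(X)$ for all $X\subseteq B$, and
\item \emph{$s$-spanning} for $N$ if $y(B\setminus X)\geq s\,(r(B)-r(X))$ for all
$X\subseteq B$.
\end{itemize}
Coordinates outside $B$ are ignored. A vector has one of these properties for a
matchoid if it has the property for each of its matroids. Thus $I$ is a matching
exactly if $\one_I$ is $1$-sparse, and $\Delta(\cM)\leq t$ exactly if $\one_E$ is
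$t$-sparse. The \emph{density} of a set $X\subseteq E$ is the least $t\geq0$ for
which $\one_X$ is $t$-sparse.

For a $t$-sparse vector $y$, a set $X$ is \emph{tight} if $y(X)=t\,r(X)$. If $B$
is tight, then $y$ is $t$-spanning. We use the following base packing theorem.

\begin{theorem}[Edmonds~\cite{Edmonds65b}]\label{thm:edmonds}
Let $s\geq0$ be an integer. A set $X\subseteq B$ contains $s$ pairwise disjoint
bases of $N$ if and only if $\one_X$ is $s$-spanning for $N$.
\end{theorem}

\section{Technical Overview of Our Results}\label{sec:overview}

We describe the proof of \Cref{thm:coloring} for $g=3$. The coloring is built in
rounds. A round removes $b\approx\sqrt\Delta$ matchings and lowers the density of
the uncolored elements by $2b/3-\Oh(1)$. There are $\Oh(\sqrt\Delta)$ rounds,
which accounts for the error term.

\subparagraph*{One Round.}
We first partition the elements into $b$ pools of density at most
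$q=\Delta/b+8$. Giving every element the value $1/q$ yields a fractional
matching in each pool. We then round all these fractional matchings together.
The pools make the resulting matchings disjoint. Rounding them together means
that the additive error is paid once per round, and not once per color.

While rounding, we keep an estimate of the set that will remain uncolored. Its
density is protected by linear equations, and we drop an equation when it
involves only constantly many undecided elements. Hence there are few equations.
Progress is possible whenever the fractional matchings can move in a space whose
dimension is a constant fraction of the number of undecided elements.

\subparagraph*{Rigid Chains.}
The dimension can be too small for one reason only. Most undecided elements may
lie on odd cycles or long chains along which consecutive values sum to one. Such
a structure must be broken by discarding an element. We can afford to discard
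one of any three consecutive elements, but the discarded elements must not
accumulate in a low-rank set of any matroid.

We therefore postpone the choice. Three consecutive elements form a
\emph{window}, and each receives a discard weight of $1/3$. These weights become
additional variables. While the choice is open, they provide a degree of
freedom. Once it is made, the remaining elements of the window lie at the end of
a chain, which again provides a degree of freedom. No element enters two
windows, so no element loses more than one third of its value.

\subparagraph*{Covers.}
For \Cref{thm:covers}, we round the complements of the covers in the dual
matroids. Discarding an element then adds it to a cover. Apart from the discard
weights, the procedure is the same.

\section{Monitors and Balanced Partitions}\label{sec:monitors}

We first describe how matroid constraints are maintained while a vector is
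rounded. We then use this to split a matchoid into pools and to obtain a coarse
coloring bound.

\subsection{Monitors}

The following standard observation lets us replace a matroid by two minors.

\begin{lemma}\label{lem:split}
Let $N$ be a matroid on $B$, let $A\subseteq B$, and let $s,t\geq0$.
\begin{enumerate}
\item If $y$ is $t$-sparse for $N$ and $A$ is tight, then $y$ is $t$-sparse for
$N|A$ and for $N/A$. If $B$ is tight as well, then the ground sets of both
minors are tight.
\item A vector that is $t$-sparse for both $N|A$ and $N/A$ is $t$-sparse for
$N$. The same holds for $s$-spanning vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
For $X\subseteq B\setminus A$, we have
$y(X)=y(X\cup A)-t\,r(A)\leq t\,(r(X\cup A)-r(A))$. Equality holds for
$X=B\setminus A$ if $B$ is tight. This proves the first statement.

For the second, let $X\subseteq B$. We add the inequalities for $X\cap A$ in
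$N|A$ and for $X\setminus A$ in $N/A$, and apply submodularity. In the two
cases, this gives
\begin{align*}
 y(X)&\leq t\,\bigl(r(X\cap A)+r(X\cup A)-r(A)\bigr)\leq t\,r(X),\\
 y(B\setminus X)&\geq s\,\bigl(r(A)-r(X\cap A)+r(B)-r(X\cup A)\bigr)
 \geq s\,\bigl(r(B)-r(X)\bigr).\qedhere
\end{align*}
\end{proof}

Each of our procedures changes a vector $y\in[0,1]^E$ by \emph{moves} along line
segments. It also keeps a shrinking set $U\subseteq E$ of \emph{undecided}
elements. Coordinates outside $U$ never change, and the procedure ends when
$U=\varnothing$.

Suppose that $y$ is initially $t$-sparse for a matchoid $\cM$, and let $C\geq0$
be an integer. A \emph{$(t,C)$-monitor for $y$ on $\cM$} keeps a list of
matroids, called \emph{blocks}. Initially these are the matroids of $\cM$, and
all are \emph{active}. We use the same symbol for a block and its ground set.
Before every move and at the end, the monitor exhaustively applies two rules to
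its active blocks.
\begin{description}
\item[Split.] If a block $B$ has a tight set $A$ with
$\varnothing\neq A\neq B$, replace it by the active blocks $B|A$ and $B/A$.
\item[Retire.] If a block contains at most $C$ undecided elements, it ceases to
be active.
\end{description}
A move \emph{respects} the monitor if it keeps $y(B)$ constant for every tight
active block $B$, and stops at the latest when a further subset of an active
block becomes tight. Thus the monitor imposes at most one linear equation per
active block. We also permit a \emph{reset}, which sets one undecided coordinate
to zero and removes it from $U$.

By \Cref{lem:split}, the vector $y$ remains $t$-sparse for all active blocks.
After the rules have been applied, no active block has a tight nonempty proper
subset. Hence the monitor allows a move of positive length in every direction
that satisfies its equations.

\begin{lemma}\label{lem:monitor}
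Suppose that all moves respect a $(t,C)$-monitor for $y$ on $\cM$.
\begin{enumerate}
\item\label{it:count} If $C\geq1$ and $U\neq\varnothing$, the monitor imposes
fewer than $2|U|/C$ equations.
\item\label{it:finite} Only finitely many moves are stopped by the monitor.
\item\label{it:sparse} If $y_e>0$ for all $e\in U$ at all times, then the final
vector is $(t+C)$-sparse for $\cM$.
\item\label{it:spanning} If all blocks are initially tight and there are no
resets, then the final vector is $(t-C)$-spanning for $\cM$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every element lies in at most two blocks, and every active block contains more
than $C$ undecided elements. This gives Statement~\ref{it:count}.

After a move that is stopped by the monitor, some block is split, is retired, or
has become tight. There are at most $2|E|$ splits. An active block can lose its
tightness only through a reset, and there are at most $|E|$ resets. This gives
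Statement~\ref{it:finite}.

At the end, all blocks are retired. Fix such a block $B$ with rank function $r$.
Let $y$ be the vector at its retirement, let $U_B$ be the set of its elements
that were then undecided, and let $y'$ be the final vector. Within $B$, the two
vectors differ only on $U_B$, by at most one per coordinate, and $|U_B|\leq C$.

Under the assumption of Statement~\ref{it:sparse}, no element of $U_B$ is a loop
of $B$, because $y$ is $t$-sparse and positive on $U_B$. If $X\subseteq B$ meets
$U_B$, then $r(X)\geq1$, and so $y'(X)\leq t\,r(X)+C\leq(t+C)\,r(X)$. Otherwise
$y'(X)=y(X)$. Thus $y'$ is $(t+C)$-sparse for every block, and \Cref{lem:split}
transfers this to $\cM$.

For Statement~\ref{it:spanning}, we may assume that $t\geq C$. Every block is
tight at its retirement, so $y$ is $t$-spanning for $B$. If $r(X)<r(B)$, then
\[
 y'(B\setminus X)\geq t\,(r(B)-r(X))-C\geq(t-C)(r(B)-r(X)).
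\]
For $r(X)=r(B)$, the required inequality is trivial. \Cref{lem:split} completes
the proof.
\end{proof}

\subsection{Splitting into Pools}

Two monitors suffice to halve a matchoid with constant error. Under repeated
halving, the errors form a geometric series.

\begin{lemma}\label{lem:pools}
Let $\cM$ be a matchoid on $E$, and let $b$ be a power of two.
\begin{enumerate}
\item If $E$ has density at most $\Delta$, then it can be partitioned into $b$
sets of density at most $\Delta/b+8$.
\item If every matroid of $\cM$ has $k$ disjoint bases, then $E$ can be
partitioned into $b$ sets, each containing at least $k/b-10$ disjoint bases of
every matroid.
\end{enumerate}
\end{lemma}
\begin{proof}
We first split $E$ into two sets. Start with $x=\frac12\one_E$, and always let
$U=\{e:0<x_e<1\}$. Run one $(\Delta/2,4)$-monitor for $x$ and another for
$\one_E-x$. While $U\neq\varnothing$, they impose fewer than $|U|$ equations in
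total, so some nonzero direction supported on $U$ satisfies all of them. Follow
this direction until a coordinate reaches $0$ or $1$, or until a monitor stops
the move. By \Cref{lem:monitor}, the procedure terminates with an integral
vector, and both resulting sets have density at most $\Delta/2+4$. Recursive
halving gives density at most $\Delta/b+4(1+\frac12+\cdots)\leq\Delta/b+8$.

For the second statement, restrict every matroid to the union of $k$ disjoint
bases. Then $\one_E$ is $k$-sparse, and every ground set is tight. The same
procedure with $k$ in place of $\Delta$ yields two sets whose indicator vectors
are $(k/2-4)$-spanning. By \Cref{thm:edmonds}, each contains at least $k/2-5$
disjoint bases of every matroid. Recursive halving gives the bound $k/b-10$.
\end{proof}

\subsection{A Coarse Coloring Bound}

The next lemma handles the elements left after the last round. Its proof follows
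the approach of Arndt et al.~\cite{AMPSZ26}: round a fractional assignment of
colors, and then resolve the remaining conflicts.

\begin{lemma}\label{lem:coarse}
Every loopless matchoid $\cM$ of density $\Delta\geq1$ satisfies
$\chi(\cM)\leq7\lceil\Delta\rceil$.
\end{lemma}
\begin{proof}
Let $K=\lceil\Delta\rceil$, and take the disjoint union of $K$ copies of $\cM$.
Its elements are the pairs $(e,i)$ with $e\in E$ and $1\leq i\leq K$. Start with
$x_{e,i}=1/K$, let $U$ always be the set of pairs with fractional value, and run
a $(1,4)$-monitor for $x$. We also maintain $\sum_ix_{e,i}=1$ for each $e$. If
such an equation involves an undecided pair, it involves at least two. Hence at
most $|U|/2$ of them are relevant, and the monitor adds fewer than $|U|/2$
equations. As in \Cref{lem:pools}, we reach an integral vector. It selects
exactly one pair for each $e\in E$.

Consider a block $B$ at its retirement. Let $J_B$ be the set of its pairs of
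value one, and let $U_B$ be the set of its at most four undecided pairs. Since
$x$ is $1$-sparse, $J_B$ is independent in $B$. For $u\in U_B$, the set
$J_B\cup\{u\}$ is also independent, because its rank is at least
$x(J_B\cup\{u\})>|J_B|$.

Join two selected pairs if they lie in a common set $U_B$. Every pair lies in at
most two blocks, so this graph has maximum degree at most six. Color it properly
with seven colors. The selected pairs with a given index $i$ and a given color
are independent in every block. By \Cref{lem:split}, they form a matching. This
partitions $E$ into $7K$ matchings.
\end{proof}

\section{Rounding with Deferred Discards}\label{sec:rounding}

Fix an odd integer $g\geq3$. We use two affine functions, one for each theorem:
\[
 \varphi_1(x)=\Bigl(1-\frac1g\Bigr)x,
 \qquad
 \varphi_2(x)=x-\frac{1-x}{g}.
\]
Each describes how much of a fractional value $x$ survives the rounding. The
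following lemma involves two matchoids on the same set. We round inside $\cN$,
and we measure the evenness of the result in $\cM$.

\begin{lemma}[Rounding lemma]\label{lem:rounding}
Let $\cN$ and $\cM$ be matchoids on $E$, where $\cN$ has odd girth at least $g$.
Let $0<\alpha<1$ be such that $\alpha\one_E$ is $1$-sparse for $\cN$.
\begin{enumerate}
\item\label{it:pack} If $\cM$ has density at most $\Delta$, then $\cN$ has a
matching $I$ such that $\one_{E\setminus I}$ is
$\bigl((1-\varphi_1(\alpha))\Delta+30g\bigr)$-sparse for $\cM$.
\item\label{it:cover} If $\varphi_2(\alpha)>0$ and the ground set of every
matroid of $\cM$ is the union of $k$ disjoint bases, then $\cN$ has a matching
$I$ such that $\one_I$ is $\bigl(\varphi_2(\alpha)k-30g\bigr)$-spanning for
$\cM$.
\end{enumerate}
\end{lemma}

We prove both statements together, with $\varphi=\varphi_1$ for the first and
$\varphi=\varphi_2$ for the second. For $0<x<1$, define the \emph{allowance}
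$\delta(x)=1-\varphi(x)/x$. It equals $1/g$ in the first case and $(1-x)/(gx)$
in the second. In both cases,
\begin{equation}\label{eq:allowance}
 \delta(x)>0\qquad\text{and}\qquad\delta(x)+\delta(1-x)\geq\frac2g.
\end{equation}
We first describe the procedure, then bound the dimension of its space of moves,
and finally derive the lemma.

\subsection{Chains and Windows}

The procedure keeps a vector $x\in[0,1]^E$, initially $\alpha\one_E$. The
undecided elements are $U=\{e:0<x_e<1\}$. We run a $(1,0)$-monitor for $x$ on
$\cN$ and call its blocks \emph{inner blocks}.

The values in a tight inner block sum to an integer, so such a block cannot
contain exactly one undecided element. A \emph{link} is a tight inner block with
exactly two undecided elements $e,f$. They satisfy $x_e+x_f=1$. A link
\emph{persists} until one of its elements is reset or both become decided.
Indeed, moves keep it tight. If it is split, then both parts are tight, so one
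part contains both $e$ and $f$ and takes over the role of the link.

Consider the multigraph on $U$ in which each link joins its two undecided
elements. Every element lies in at most two inner blocks, so the components are
paths and cycles. We call them \emph{chains}. Paths with one element and cycles
with two elements are allowed.

\begin{lemma}\label{lem:odd}
If a chain is an odd cycle, then it has at least $g$ elements, all of value
$1/2$.
\end{lemma}
\begin{proof}
Consecutive values sum to one, so on an odd cycle they all equal $1/2$. Each
element of the chain lies in two links. These are minors of the two distinct
matroids of $\cN$ that contain the element. The chain therefore gives a closed
walk of the same length in the graph of $\cN$. An odd closed walk contains an
odd cycle, so its length is at least $g$.
\end{proof}

The procedure also keeps a \emph{credit} $z_e$ for each element. An element is
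\emph{fresh} if it is undecided and has never been placed in a window. Its credit
is then $z_e=\varphi(x_e)$. Initially, all elements are fresh and have positive
credit. The credit of a decided element never changes. Between moves, we
exhaustively apply the monitor rules and the following three rules, giving
priority to the first two.

\begin{description}
\item[Expire.] If a fresh element $e$ has $z_e=0$, reset $x_e$ to zero.

\item[Close a window.] If an open window contains an element $e$ with discard
weight $d_e=1$, reset $x_e$ to zero and declare the window \emph{closed}.

\item[Open a window.] Let $W$ be a set of fresh elements that consists either of
$g+1$ consecutive elements of a chain, or of all elements of a cyclic chain of
length $g$. Declare $W$ an \emph{open window}. For $e\in W$, define the
\emph{discard weight} $d_e$ and a constant $c_e$ by
\[
 d_e=\frac{\delta(x_e)}{\sum_{f\in W}\delta(x_f)},
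 \qquad
 c_e=\frac{1-\delta(x_e)}{1-d_e}.
\]
From now on, the credit of $e$ is $z_e=c_e(1-d_e)x_e$.
\end{description}

A \emph{move} changes $x$ and $d$ along a line, subject to the following
conditions.
\begin{itemize}
\item It changes $x$ only on undecided elements outside the open windows, and it
satisfies the equations of the inner monitor.
\item It changes only positive discard weights in open windows, and it keeps
their sum equal to one in each window.
\end{itemize}
Let $L$ be the linear space of directions satisfying these conditions. A move
stops as soon as a value $x_e$ reaches $0$ or $1$, a discard weight reaches
zero, the credit of a fresh element reaches zero, or a monitor stops it. For no
element do $x_e$ and $d_e$ change simultaneously. Hence $z$ also moves along a
line, and its direction depends linearly on the direction in $L$.

\begin{lemma}\label{lem:credit}
The three rules do not change $z$, and $0\leq z\leq x$ holds throughout.
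\end{lemma}
\begin{proof}
Consider the opening of a window $W$. If $|W|=g+1$, then $W$ consists of
$(g+1)/2$ pairs whose values sum to one. If $|W|=g$, then all its values are
$1/2$ by \Cref{lem:odd}. In both cases, \eqref{eq:allowance} gives
$\sum_{f\in W}\delta(x_f)\geq1$. Since no element can expire, every $e\in W$ has
$\varphi(x_e)>0$. Therefore
\[
 0<d_e\leq\delta(x_e)<1\qquad\text{and}\qquad0<c_e\leq1.
\]
The new credit is $c_e(1-d_e)x_e=(1-\delta(x_e))x_e=\varphi(x_e)$, as before.
The other two rules reset only elements of credit zero.

For elements that have entered a window, $0\leq z_e\leq x_e$ follows from
$c_e,d_e\in[0,1]$. For fresh elements, it follows from $\varphi(x)\leq x$ and
the stopping rule. A decided element retains the inequalities.
\end{proof}

The next lemma explains why an element never needs to enter a second window.

\begin{lemma}\label{lem:ends}
The elements of an open window are consecutive in one chain. Undecided elements
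of closed windows occur only in chains that are paths. In each such chain, they
form at most two end segments, each with at most $g$ elements.
\end{lemma}
\begin{proof}
List a window as $e_1,\ldots,e_\ell$, where $\ell\leq g+1$ and consecutive
elements are joined by links. While the window is open, none of its values
changes, so these links persist. This proves the first statement.

Suppose that the window is closed by resetting $e_j$. Its other elements are
never reset, as they are not fresh and belong to no other window. Consider the
segment $e_{j+1},\ldots,e_\ell$, if it is nonempty. Its internal links persist,
so its elements remain consecutive until they all become decided at once. The
former link between $e_j$ and $e_{j+1}$ now contains only one undecided element,
and neither it nor any of its minors can become a link again. Thus $e_{j+1}$
lies in at most one link and is an end of its chain. The same argument applies
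to $e_1,\ldots,e_{j-1}$. All such segments are disjoint, and a path has at most
two ends.
\end{proof}

\subsection{Counting Degrees of Freedom}

We now show that the space of moves is always large.

\begin{lemma}\label{lem:dimension}
If no rule is applicable, then $\dim L\geq|U|/(15g)$.
\end{lemma}
\begin{proof}
Let $a$, $h$, and $o$ be the numbers of chains that are paths, even cycles, and
odd cycles, respectively. Let $w$ be the number of open windows. Let
$K\subseteq\mathbb{R}^U$ be the space of directions that satisfy the equations
of the inner monitor.

\emph{The dimension of $K$.}
Every path and every even cycle supports a vector with alternating entries
$\pm1$. These $a+h$ vectors are linearly independent and satisfy the equations of
all links. Every other tight inner block that meets $U$ contains at least three
undecided elements. Cyclic chains do not meet such blocks, and each path has at
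most two incidences with them. Hence there are at most $2a/3$ such blocks, and
\[
 \dim K\geq a/3+h.
\]

\emph{The dimension of $L$.}
By \Cref{lem:ends}, a vector in $K$ vanishes on an open window as soon as it
vanishes on one of its elements. Keeping $x$ fixed on the open windows therefore
costs at most $w$ dimensions. No window can be closed, so each open window has at
least two positive discard weights and contributes at least one dimension of its
own. Consequently,
\[
 \dim L\geq\max\{\dim K-w,0\}+w=\max\{\dim K,w\}.
\]

\emph{The size of $U$.}
Consider a chain with $p$ open windows. Delete these windows and the end segments
from \Cref{lem:ends}. What remains are at most $p+1$ runs of fresh elements. No
window can be opened, so each run has at most $g$ elements. The length of the
chain is thus at most
\[
 p(g+1)+2g+(p+1)g\leq3g(p+1).
\]
An odd cycle contains no element of a closed window. By \Cref{lem:odd}, it cannot
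be entirely fresh, since we could then open a window in it. Hence it contains an
open window, and $o\leq w$. Summing over all chains gives
\[
 |U|\leq3g(w+a+h+o)\leq3g(2w+3\dim K)\leq15g\dim L.\qedhere
\]
\end{proof}

\subsection{Completing the Proof}

It remains to add a second monitor that controls the credits.

\begin{proof}[Proof of \Cref{lem:rounding}]
For Statement~\ref{it:pack}, let $y=\one_E-z$ and
$t=(1-\varphi_1(\alpha))\Delta$. For Statement~\ref{it:cover}, let $y=z$ and
$t=\varphi_2(\alpha)k$. In both cases, $y$ is initially $t$-sparse for $\cM$. In
the second case, all ground sets of $\cM$ are initially tight. We run a
$(t,30g)$-monitor for $y$ on $\cM$, with the same undecided set $U$, and call it
the \emph{outer monitor}. By \Cref{lem:credit}, the vector $y$ stays in
$[0,1]^E$ and changes only during moves. In particular, it is never reset.

Suppose that $U\neq\varnothing$ and no rule is applicable. The outer monitor
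imposes fewer than $|U|/(15g)$ equations, and they are linear on $L$. By
\Cref{lem:dimension}, some nonzero direction in $L$ satisfies all of them. We
follow it until the move stops, which happens because $x$ and $d$ are bounded.

Each element becomes decided once, enters at most one window, and loses its
discard weight at most once. A fresh element whose credit reaches zero becomes
decided. By \Cref{lem:monitor}, the two monitors stop only finitely many moves.
Hence the procedure ends with $x=\one_I$ for some set $I$. Applying
Statement~\ref{it:sparse} of \Cref{lem:monitor} to the inner monitor shows that
$\one_I$ is $1$-sparse for $\cN$. Thus $I$ is a matching.

In the first case, every undecided element satisfies $y_e\geq1-x_e>0$. By
\Cref{lem:monitor}, the final vector $y$ is $(t+30g)$-sparse for $\cM$. So is
$\one_{E\setminus I}$, since $\one_{E\setminus I}\leq y$. In the second case, the
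final vector $y$ is $(t-30g)$-spanning for $\cM$. So is $\one_I$, since
$\one_I\geq y$.
\end{proof}

\section{The Shannon and Gupta Bounds}\label{sec:bounds}

We now apply the rounding lemma repeatedly. In each application, $\cN$ contains
one matroid for every pair of a vertex and a pool.

\subsection{Coloring}\label{sec:coloring}

\begin{proof}[Proof of \Cref{thm:coloring}]
Let $\theta=1-1/g\geq2/3$. We restrict $\cM$ to the uncolored elements and write
$D$ for their density. While $D\geq228^2g$, we perform the following round.

\emph{One round.}
Choose a power of two $b$ with $\frac12\sqrt{gD}<b\leq\sqrt{gD}$. By
\Cref{lem:pools}, the uncolored elements can be partitioned into pools
$P_1,\ldots,P_b$ of density at most $q=D/b+8$. Let $\cN$ consist of the matroids
$M_v|(E_v\cap P_i)$ for all $v$ and $i$. Its graph is a disjoint union of
subgraphs of the graph of $\cM$, so its odd girth is at least $g$. The constant
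vector with entries $1/q$ is $1$-sparse for $\cN$.

Apply Statement~\ref{it:pack} of \Cref{lem:rounding} with $\alpha=1/q$, and let
$I$ be the resulting set. The sets $I\cap P_i$ are $b$ matchings of $\cM$, and we
give each a new color. Since
\[
 \frac Dq=\frac{b}{1+8b/D}\geq b-\frac{8b^2}{D}\geq b-8g,
\]
the remaining elements have density
\begin{equation}\label{eq:round}
 D'\leq D-\theta\,\frac Dq+30g\leq D-\theta b+38g.
\end{equation}

\emph{The number of colors.}
We have $\theta b\geq\frac13\sqrt{gD}$ and $38g\leq\frac16\sqrt{gD}$. Thus
$D'\leq D-\frac16\sqrt{gD}$, which implies $\sqrt{D'}\leq\sqrt D-\sqrt g/12$.
There are therefore at most $12\sqrt{\Delta/g}$ rounds. Summing
\eqref{eq:round} shows that they use at most
\[
 \frac{\Delta+456\sqrt{g\Delta}}{\theta}
\]
colors in total. The elements left at the end have density at most
$\min\{\Delta,228^2g\}\leq228\sqrt{g\Delta}$. By \Cref{lem:coarse}, they need
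only $\Oh(\sqrt{g\Delta})$ further colors.
\end{proof}

\subsection{Packing Covers}\label{sec:covers}

Here the set $I$ of the rounding lemma consists of the elements that we keep for
later rounds.

\begin{proof}[Proof of \Cref{thm:covers}]
Let $\eta=1+1/g\leq4/3$. We maintain an integer $s$, initially $k$, such that
the unused elements contain $s$ disjoint bases of every matroid. While
$s\geq400g$, we perform the following round.

\emph{One round.}
Restrict every $M_v$ to the union of $s$ such bases. This preserves its rank.
Choose a power of two $b$ with $\frac12\sqrt{gs}<b\leq\sqrt{gs}$, and note that
$b\leq s/20$. By \Cref{lem:pools}, the unused elements can be partitioned into
pools $P_1,\ldots,P_b$, each containing at least $q=s/b-10\geq10$ disjoint bases
of every matroid.

Let $\cN$ consist of the duals of the matroids $M_v|(E_v\cap P_i)$. As before,
its odd girth is at least $g$. Fix $B=E_v\cap P_i$ and $X\subseteq B$. Every
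basis in $B$ has at least $r_v(B)-r_v(B\setminus X)$ elements in $X$, so
$|X|\geq q\,(r_v(B)-r_v(B\setminus X))$. By \eqref{eq:dual}, the dual rank of $X$
is at least $(1-1/q)|X|$. Hence we may apply Statement~\ref{it:cover} of
\Cref{lem:rounding} with $\alpha=1-1/q$, where
$\varphi_2(\alpha)=1-\eta/q>0$.

Let $I$ be the resulting matching of $\cN$. By duality, the sets
$P_i\setminus I$ are $b$ disjoint covers of $\cM$. Moreover, $\one_I$ is
$(s-\eta s/q-30g)$-spanning. Since $10b/s\leq1/2$, we have
\[
 \frac sq=\frac{b}{1-10b/s}\leq b+\frac{20b^2}{s}\leq b+20g.
\]
By \Cref{thm:edmonds}, the set $I$ contains
$s'=\lfloor s-\eta b-57g\rfloor>0$ disjoint bases of every matroid. We continue
with $I$ as the set of unused elements and with $s'$ in place of $s$.

\emph{The number of covers.}
Since $s'\leq s-\frac12\sqrt{gs}$, we have $\sqrt{s'}\leq\sqrt s-\sqrt g/4$.
Hence there are at most $4\sqrt{k/g}$ rounds. Each satisfies
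$s-s'\leq\eta b+58g$, and the final value of $s$ is at most
$\min\{k,400g\}\leq20\sqrt{gk}$. The total number of covers is therefore at
least $(k-252\sqrt{gk})/\eta$.
\end{proof}

\subsection{Tightness}\label{sec:tightness}

The classical examples for multigraphs show that neither leading constant can be
improved.

\begin{proposition}\label{prop:tight}
For every odd $g\geq3$ and every even $k\geq2$, there is a matchoid of odd girth
$g$ and density $k$, with $k$ disjoint bases in every matroid, that needs at
least $gk/(g-1)$ colors and has at most $gk/(g+1)$ disjoint covers.
\end{proposition}
\begin{proof}
Replace each edge of a cycle of length $g$ by $k/2$ parallel edges, and give
every vertex the uniform matroid of rank one on its incident edges. There are
$gk/2$ elements. A matching contains at most $(g-1)/2$ of them, and a cover
contains at least $(g+1)/2$.
\end{proof}

\section{Conclusion}

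We determined the worst-case asymptotics of two partition problems in matchoids.
\begin{itemize}
\item \emph{Coloring.} Density $\Delta$ guarantees a coloring with
$3\Delta/2+\Oh(\sqrt\Delta)$ colors.
\item \emph{Packing.} The presence of $k$ disjoint bases in every matroid
guarantees $3k/4-\Oh(\sqrt k)$ disjoint covers.
\end{itemize}
For every odd girth, the leading constants for arbitrary matroids are the same as
for multigraphs. We close with three questions.
\begin{enumerate}
\item Does $\chi(\cM)\leq\lfloor3\Delta/2\rfloor$ hold whenever the density is at
most an integer $\Delta$? Our error term balances the loss from forming pools
against the constant loss per round, so a different argument seems necessary.
\item Is $\chi(\cM)$ asymptotic to the fractional chromatic number of $\cM$, as in
Kahn's theorem for multigraphs~\cite{Kahn96}? Our procedure pays for short odd
chains even when they could have been avoided.
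\item Do $(p-1+1/p+o(1))\Delta$ colors suffice if each element lies in at most
$p$ matroids? We proved the case $p=2$. For $p\geq3$, the structures that block
the rounding are no longer paths and cycles, and the proof of
\Cref{lem:dimension} does not apply.
\end{enumerate}

\end{document}
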